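\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Circular law]{Circular law, variance profiles and arbitrary entry distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=(\sqrt{s_{ij}}\,\xi_{ij})$ be an $n\times n$ matrix, where the $\xi_{ij}$ are i.i.d.\ with mean zero and variance one and $(s_{ij})$ is doubly stochastic with largest entry $1/W$. Suppose that the variances are not too small on diagonal blocks of polylogarithmic size. We prove that the circular law holds with probability one if $W\ge n^{1/3}\log^3n$, and the exponent $1/3$ is optimal. For symmetric profiles a power of $\log n$ suffices. No density and no moment beyond the second is required. In particular, the result covers band matrices with Bernoulli entries in every dimension.
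\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a complex random variable with $E\xi=0$ and $E|\xi|^2=1$, and let $\xi_{ij}$ be independent copies of it. Given a doubly stochastic $n\times n$ matrix $S=(s_{ij})$, the \emph{variance profile}, put
\[
X=(\sqrt{s_{ij}}\,\xi_{ij}),\qquad W=\frac1{\max_{i,j}s_{ij}},\qquad
\mu_n=\frac1n\sum_{i=1}^n\delta_{\lambda_i(X)} .
\]
The \emph{circular law} asserts that $\mu_n$ tends to the uniform distribution on the unit disk.

For $s_{ij}=1/n$ the question is settled. After the work of Girko \cite{Gi}, Bai \cite{Ba} and G\"otze and Tikhomirov \cite{GT}, Pan and Zhou \cite{PZ} obtained almost sure convergence for every $\xi$ with a finite fourth moment. Tao and Vu \cite{TV} reduced this to the second moment. Randomly diluted matrices are treated in \cite{RT,SSS}, and profiles with $W$ of order $n$ in \cite{CHNR}. Tikhomirov \cite[Problems 8 and 9]{Ti} asked what happens for sparse deterministic profiles. Three methods have been applied to them.

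1. {\it Smallest singular value.} A lower bound for the smallest singular value of $X-zI$ is combined with a count of the small singular values. This requires $W$ to be a large power of $n$. Discrete entries are allowed for block bands in \cite{JJLO}, and for one-dimensional scalar bands with real subgaussian entries in \cite{H1}.

2. {\it Transfer matrices.} Han \cite{H2} reached $W\to\infty$ for one-dimensional bands when $\xi$ has a bounded density and a finite third moment. Without a density he reached $W\gg\log n$, for real subgaussian $\xi$ and the periodic block tridiagonal profile. He lists the case of narrow scalar bands with Bernoulli entries as open.

3. {\it Second moment.} Han and Song \cite{HS} compare $|\det(X-zI)|^2$ with its mean. They prove the circular law for every doubly stochastic profile with $W\to\infty$, provided that $\xi$ satisfies a Dini condition, which excludes atoms. They also show that an atom can destroy the circular law when $W\ge n^\alpha$, for any given $\alpha<1/3$.

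In this paper we allow every $\xi$, and we show that $1/3$ is the true threshold under the following condition, in which $D\ge1$ is any fixed number.

\medskip
\noindent{\bf (H)} {\it The index set can be partitioned into blocks of size at least $(\log n)^{20}$ such that $s_{ij}\ge W^{-D}$ whenever $i$ and $j$ lie in the same block.}
\medskip

These blocks may carry a vanishing share of the variance. Write $S(\cR,\cC)=\sum_{i\in\cR,j\in\cC}s_{ij}$. Here is the main result.

\begin{theorem}\label{main}
Let $E\xi=0$ and $E|\xi|^2=1$. Let $S$ be doubly stochastic and satisfy {\rm(H)}. Assume one of the following:
\begin{enumerate}
\item[(i)] $S$ is symmetric and $W\ge(\log n)^{400}$;
\item[(ii)] $W\ge n^{1/3}(\log n)^3$;
\item[(iii)] $W\ge n^{\varepsilon_0}$ for a fixed $\varepsilon_0>0$, and $S(\cR,\cR^c)\ge(\log n)^4/W$ for every nonempty proper set $\cR$ of indices.
\end{enumerate}
Then, with probability one, $\mu_n$ converges weakly to the uniform distribution on the unit disk.
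\end{theorem}

The matrices for different $n$ may be coupled arbitrarily. The choice $s_{ij}=1/n$ gives the circular laws of \cite{PZ} and \cite{TV}. Cutting a torus into boxes, we obtain the following from case (i).

\begin{corollary}
Index $X$ by a discrete torus $(\mathbb Z/N\mathbb Z)^d$ with $d$ fixed. Let $s_{xy}=1/W$ for the $W$ points $y$ in a ball of given radius around $x$, and $s_{xy}=0$ otherwise. If $W\ge(\log n)^{400}$, the circular law holds almost surely for every $\xi$ with mean zero and variance one.
\end{corollary}

\begin{remark}\label{sharp}
Case {\rm(ii)} is optimal up to the logarithm. The obstruction at $n^{1/3}$, found in \cite{HS}, persists under {\rm(H)}. If $P(\xi=0)>0$, there are profiles satisfying {\rm(H)} for which the circular law fails as soon as $W^3\log n=o(n)$. See Section \ref{example}.
\end{remark}

\begin{remark}
We do not know how to remove {\rm(H)}, nor how to reach $W\to\infty$ in case {\rm(i)}. The logarithmic exponents are not optimized. For the particular discrete model of \cite{H2}, the condition there is weaker than ours.
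\end{remark}

We never estimate the smallest singular value of $X-zI$. In its place we show that the determinant is almost as large as certain minors. Put
\[
L=\log n,\quad w=\log W,\quad \delta=W^{-1/40},\quad K=\lfloor L^{20}\rfloor,\quad k=\lceil L^{15}\rceil .
\]
In all three cases $L^{400}\le W\le n$ for large $n$. After subdivision we may assume that the blocks $V_1,\dots,V_m$ in (H) have sizes between $K$ and $2K$. For a set $I$ of indices let $I_c=I\cap V_c$. A pair $(I,J)$ is \emph{balanced} if $|I_c|=|J_c|\ge k$ for all $c$. We write $B(I,J)$ for the determinant of $B$ with the rows $I$ and the columns $J$ removed.

\begin{theorem}\label{minor}
Assume {\rm(H)} and $L^{400}\le W\le n$. Let $B=X+A$ with $A$ deterministic. With probability $1-O(n^{-2})$ there is a balanced pair $(I,J)$ such that
\begin{align}
\delta^{|I|}|B(I,J)|&\ge2^{-m}\max_{(I',J')\text{ balanced}}\delta^{|I'|}|B(I',J')|,\label{m1}\\
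|\det B|&\ge W^{-D|I|}e^{-n/L}|B(I,J)|.\label{m2}
\end{align}
\end{theorem}

To find a large balanced minor we use an inequality of Gurvits \cite{Gu}. It reduces the task to a lower bound for a regularized determinant which is uniform over diagonal rescalings of the matrix.

\begin{remark}
Several ideas are borrowed. The comparison of a determinant with its second moment goes back to \cite{GG}, and was brought to this problem, together with lower bounds for permanents, in \cite{HS}. Completing a nearly full product of singular values with fresh randomness is the strategy of \cite{SSS}. Replacing rows by lazier ones is due to \cite{KKS}, and sparse vectors are handled as in \cite{RV}. The rescalings extend the imaginary gauge transformations of \cite{HN}.
\end{remark}

Throughout, $n$ is large. Constants $C,c>0$ may depend on $\xi$, $D$, $\varepsilon_0$ and the spectral parameter $z$. Section 2 proves Theorem \ref{minor}, and Section 3 proves Theorem \ref{main}.

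\section{Smallest singular value and balanced minors}

We first compare the entries with bounded symmetric variables. This removes all deterministic shifts and leaves a smallest singular value problem in dimension $k$.

\subsection{Small ball probability}

\begin{definition}
A complex random variable $Y$ dominates $T$ if $|Ee^{i\re(uT)}|\le Ee^{i\re(uY)}$ for all $u\in\mathbb C$.
\end{definition}

Adding a constant to $T$ does not affect this relation, and $0$ dominates every variable. Let $\xi'$ be an independent copy of $\xi$. Fix $R_0$ such that the event
\[
\mathcal E=\{|\xi|\le R_0,\ |\xi'|\le R_0,\ |\xi-\xi'|\ge1/R_0\}
\]
has positive probability. Let $\zeta$ equal $(\xi-\xi')1_{\mathcal E}$ or $0$ according to an independent fair coin. If $\phi$ is the characteristic function of $\xi$, then
\[
Ee^{i\re(u\zeta)}=1-\tfrac12E\big[(1-\cos\re(u(\xi-\xi')))1_{\mathcal E}\big]\ge\tfrac12(1+|\phi(u)|^2)\ge|\phi(u)|.
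\]
So $\zeta$ dominates $\xi$, and it dominates itself. The same computation shows that it dominates $\xi$ conditioned on $|\xi|\le R$, for any $R\ge R_0$. Below, $\zeta_j$ and $\zeta_{ij}$ are independent copies of $\zeta$.

\begin{lemma}\label{comp}
Let $T$ and $Y$ be matrices with independent entries such that $Y_{ij}$ dominates $T_{ij}$. Let $\Psi$ be the sum of the squared moduli of all minors of a given order or, for a single row, any nonnegative Hermitian form. Then $Ee^{-a\Psi(T)}\le Ee^{-a\Psi(Y)}$ for $a>0$. Consequently, for $b,x>0$,
\[
P(\Psi(T)\le b)\le eP(\Psi(Y)\le xb)+e^{1-x}.
\]
\end{lemma}

\begin{proof}
As a function of one row $y$, $a\Psi$ is a constant plus a nonnegative Hermitian form. Hence $e^{-a\Psi}$ is a positive multiple of $E_g\exp(i\re\sum_jg_jy_j)$ for a centered Gaussian vector $g$. Integrating over $y$ first, we see that replacing a row of $T$ by the corresponding row of $Y$ does not decrease the expectation. Do this for every row. For the last assertion take $a=1/b$.
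\end{proof}

\begin{lemma}\label{laplace}
There is $c_0\in(0,1)$ with the following property. Let $y=(b_j\zeta_j)$ with $0\le b_j\le\sqrt\tau$, let $0\le A\le I$, and put $v=\sum_jb_j^2A_{jj}$. Then $Ee^{-a\,yAy^*}\le e^{-c_0av}$ for $0\le a\le c_0/\tau$.
\end{lemma}

\begin{proof}
Split $yAy^*=Q_1+Q_2$ into its diagonal and off-diagonal parts. The terms of $Q_1$ are independent, nonnegative and $O(\tau)$, so $Ee^{-2aQ_1}\le e^{-cav}$ when $a\tau$ is small. Given the $\zeta_j$ up to sign, $Q_2$ is a Rademacher chaos. Its matrix has norm $O(\tau)$ and squared Hilbert--Schmidt norm $O(\tau v)$. The Laplace transform form of the Hanson--Wright inequality \cite[proof of Theorem 1.1]{HW} gives $Ee^{-2aQ_2}\le e^{Ca^2\tau v}$ when $a\tau$ is small. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{smin}
Let $Y=(b_{ij}\zeta_{ij})$ be a $k\times k$ matrix with $n^{-D}\le b_{ij}\le1$, except for at most $L$ positions where $b_{ij}=0$. Then
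\[
P(s_{\min}(Y)\le e^{-L^3})\le n^{-4}.
\]
\end{lemma}

\begin{proof}
Divide the columns into groups of sizes between $L^3$ and $2L^3$. A matrix has \emph{type $j$} if it arises from $Y$ by choosing $j$ rows and, in each of them, replacing the entries outside one group by zero. These rows are \emph{thin} and the others are \emph{full}. Put $j_0=\lceil L^{3/2}\rceil$, $s=\lfloor L^{13}\rfloor$ and $\eta=n^{-2D-4}$.

{\it Step 1.} Let $Y'$ have type $j\le j_0$. We claim that outside an event of probability $e^{-L^2}$:
\begin{enumerate}
\item[(a)] every unit vector $u$ with $\|u^TY'\|\le\eta$ has $|u_i|\ge\eta$ for at least $s$ full rows $i$;
\item[(b)] every unit vector annihilated by all rows but one has at least $s$ coordinates of modulus at least $\eta$.
\end{enumerate}
Note that $\|Y'\|\le2R_0k$. If $u$ is fixed and row $i$ has $r$ nonzero coefficients, the symmetry of $\zeta$ and the independence of the columns give
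\begin{equation}\label{one}
P\big(\|u^TY'\|<|u_i|n^{-D}/R_0\big)\le e^{-cr}.
\end{equation}
Suppose that $u$ violates (a). If $|u_i|\ge n^{-D-2}$ for some full row, approximate $u$ within $2\eta\sqrt k$ by a point of an $\eta$-net of the vectors in the unit ball with at most $s+j_0$ nonzero coordinates. This net has $e^{O(L^{14})}$ points, and \eqref{one} applies with $r\ge k-L$. Otherwise approximate $u$ within $2\sqrt k\,n^{-D-2}$ by a point of an $\eta$-net of the vectors supported on the thin rows. This net has $e^{O(L^{5/2})}$ points. The approximating vector has a coordinate of modulus at least $1/(2\sqrt k)$, and \eqref{one} applies with $r\ge L^3-L$. This proves (a). Assertion (b) follows as in the first case, with rows and columns exchanged and a union bound over the omitted row.

{\it Step 2.} Let $y=(b_j\zeta_j)$ be a full row and $y_G$ its restriction to a group $G$. Let $v$ be a fixed vector with $s$ coordinates of modulus at least $\eta$, and let $0<x\le\eta n^{-D}$. We claim that, for at least half of the groups,
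\begin{equation}\label{swap}
P(|y\cdot v|\le x)\le CL^{-3}\big(P(|y_G\cdot v|\le Lx)+e^{-L^2}\big).
\end{equation}
Order the groups by $m_G=\max_{j\in G}|b_jv_j|$ and take $G$ in the lower half. At least $cL^{12}$ indices $j\notin G$ satisfy $|b_jv_j|\ge x_G:=\max(m_G,x)$. Indeed, if $m_G\ge x$ we take one index from each higher group, and otherwise we use the large coordinates of $v$.

The event $|y\cdot v|\le x$ forces $|(y-y_G)\cdot v|\le CL^3x_G$. Condition on the $\zeta_j$ up to sign. Except with probability $e^{-cL^{12}}$, at least $cL^{12}$ terms of this sum have real part of modulus at least $cx_G$, or the same holds for the imaginary parts. The Erd\H os--Littlewood--Offord inequality therefore bounds the probability by $CL^3/L^6$. Given $y-y_G$, Lemma \ref{comp} bounds the probability of $|y\cdot v|\le x$ by $eP(|y_G\cdot v|\le Lx)+e^{1-L^2}$. This proves \eqref{swap}. After doubling $C$, we may average its right side over all groups.

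{\it Step 3.} Let $p_j(x)$ be the maximum of $P(s_{\min}\le x)$ over matrices of type $j$. For each full row $y_i$ choose a unit vector $v_i$, depending only on the other rows and annihilated by them. If $s_{\min}\le x\le\eta^2n^{-D}$ and (a) holds, then $|y_i\cdot v_i|\le x/\eta$ for at least $s$ full rows. Thinning row $i$ to $G$ produces a matrix of type $j+1$ with $s_{\min}\le|(y_i)_G\cdot v_i|$. Since $k/s\le2L^2$, Markov's inequality, (b) and \eqref{swap} give
\[
p_j(x)\le e^{-L^2}+CL^{-1}\big(p_{j+1}(Lx/\eta)+e^{-L^2}\big).
\]
As $(L/\eta)^{j_0}=e^{O(L^{5/2})}$, we can iterate this $j_0$ times starting from $x=e^{-L^3}$. We get $p_0(e^{-L^3})\le3e^{-L^2}+2^{-j_0}\le n^{-4}$.
\end{proof}

\subsection{Proof of Theorem \ref{minor}}

Call a position in a diagonal block $V_c\times V_c$ \emph{light} if $|\xi_{ij}|\le W^{1/4}$. Reveal the set of light positions and the entries at all other positions. The light entries remain independent. A block has more than $L$ positions that are not light with probability at most $(4K^2W^{-1/2})^L\le n^{-4}$, and we assume that this happens in no block.

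Write $\omega(H;I,J)=\delta^{|I|}|H(I,J)|$. Let $E$ consist of some of the light entries of $X$ in block $c$. Then
\[
\sum_{i,j}|E_{ij}|\le4K^2W^{-1/4}\le\delta/4,
\]
so the moduli of the minors of $E$ of order $r$ sum to at most $(\delta/4)^r/r!$. Expanding the determinant of a sum and using $e^{1/4}-1<1/3$, we get
\begin{equation}\label{lip}
|\omega(H+E;I,J)-\omega(H;I,J)|\le\tfrac13\max\omega(H;I',J').
\end{equation}
The maximum is over the pairs obtained from $(I,J)$ by adding equally many elements of $V_c$ to both sets. If $(I,J)$ is balanced, so are these pairs.

Let $B_0$ be $B$ with the light entries of $X$ replaced by zero. By \eqref{lip}, the maximum of $\omega(B_0;\cdot)$ over balanced pairs is at least $(3/4)^m$ times that of $\omega(B;\cdot)$. For $c=1,\dots,m$ proceed as follows. Among the balanced pairs with the parts already fixed in the blocks $1,\dots,c-1$, choose one maximizing $\omega(B_{c-1};\cdot)$, and fix its part $(I_c,J_c)$. Then reveal the light entries of block $c$ outside $I_c\times J_c$, and add them to $B_{c-1}$ to form $B_c$. By \eqref{lip}, the constrained maximum retains at least $2/3$ of its value at each step. The final pair $(I,J)$ has $B_m(I,J)=B(I,J)$, so it satisfies \eqref{m1}.

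The light entries in the sets $I_c\times J_c$ have not been used. Conditionally, they are still independent and have their truncated laws. We may assume $B(I,J)\ne0$.

Next we shrink all the $I_c$ and $J_c$ to size $k$. If $|I_c|>k$, take $i\in I_c$ and reveal its row. For each light position $(i,j)$ with $j\in J_c$, the minor $B(I\setminus\{i\},J\setminus\{j\})$ equals $\pm X_{ij}B(I,J)$ plus a previously known quantity. Its modulus is at least $W^{-D}|B(I,J)|$ with probability bounded below, independently in $j$. So a suitable $j$ exists with probability at least $1-n^{-4}$. Remove $i$ from $I$ and $j$ from $J$, reveal column $j$, and repeat. The total loss is at most the factor $W^{-D|I|}$ in \eqref{m2}.

The Schur complement of the resulting submatrix is a known matrix plus the unrevealed entries, which lie in $m$ diagonal blocks of size $k$. It is dominated entrywise by a block diagonal matrix $Y$ whose blocks satisfy Lemma \ref{smin}. Hence $|\det Y|>e^{-mkL^3}$ with probability at least $1-n^{-3}$. By Lemma \ref{comp}, the determinant of the Schur complement has modulus at least $e^{-mkL^3}/L\ge e^{-n/L}$ with probability $1-O(n^{-3})$. This proves \eqref{m2}. \qed

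\section{Convergence of the logarithmic potential and the circular law}

Fix $z$ with $\theta=|z|^2\in(0,1)$ and let $B=X-zI$. We will show that $n^{-1}\log|\det B|^2\to\theta-1$. For a square matrix $H$, the Cauchy--Binet formula gives
\begin{equation}\label{cb}
\det(t+HH^*)=\sum_{|I|=|J|}t^{|I|}|H(I,J)|^2.
\end{equation}
We write $\Delta(H)=\det(I+HH^*)$, also for rectangular $H$.

\subsection{Means of regularized determinants}

A \emph{matching} is a set of positions in distinct rows and distinct columns. For a nonnegative matrix $\omega$ let $Z(\omega)=\sum_{\mathcal M}\prod_{e\in\mathcal M}\omega_e$, where the sum is over all matchings. If $x\ge0$ has row and column sums at most one, then
\begin{equation}\label{bethe}
\log Z(\omega)\ge\sum_e\Big(x_e\log\frac{\omega_e}{x_e}+(1-x_e)\log(1-x_e)\Big).
\end{equation}
This is Lelarge's extension \cite[Theorem 4]{Le} of the permanent inequality of Schrijver and Gurvits. We have dropped his nonnegative vertex terms. His polynomial prefactor and the integrality of $\sum x_e$ are removed by taking many disjoint copies.

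The unregularized form of the next estimate is in \cite{HS}.

\begin{lemma}\label{upper}
With probability at least $1-n^{-2}$,
\[
\log\det(\delta+BB^*)\le n(\theta-1)+o(n).
\]
\end{lemma}

\begin{proof}
By Markov's inequality it suffices to bound the mean. For $t\ge\delta$, \eqref{cb} gives $E\det(t+BB^*)=t^nZ(\omega)$ with $\omega=(S+\theta I)/t$. Regard $\omega$ as a weighted bipartite graph $G$ on the rows and columns, and put $p_v(G)=Z(G-v)/Z(G)$. This is the probability that $v$ is unmatched, and
\[
1/p_v(G)=1+\sum_u\omega_{vu}p_u(G-v).
\]
By the path identity of Heilmann and Lieb \cite{HL}, deleting a vertex of a bipartite graph increases $p_u$ on the opposite side and decreases it on the same side. The difference between the numbers of unmatched vertices on the two sides is deterministic. Therefore $\sum_{u\ne v}|p_u(G-v)-p_u(G)|=1-p_v(G)\le1$. The same facts hold in every subgraph.

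Let $p_i$ and $q_i$ be the values for row $i$ and column $i$. Apply the recursion, and apply it once more to the term containing $\theta$. With $\epsilon_t=(t^{-1}+t^{-2})/W$ we find
\begin{align*}
\frac1{p_i}&=1+\frac{(Sq)_i}t+\frac\theta{t+(S^Tp)_i}+O(\epsilon_t),\\
\frac1{q_i}&=1+\frac{(S^Tp)_i}t+\frac\theta{t+(Sq)_i}+O(\epsilon_t).
\end{align*}
Let $p_*$ be the unique positive solution of $1/p_*=1+p_*/t+\theta/(t+p_*)$, and let $\kappa=\max_i\max(p_i/p_*,p_*/q_i)$. If $\kappa>1$, double stochasticity gives
\[
\frac1{p_i}\ge1+\frac{1/p_*-1}\kappa-O(\epsilon_t),\qquad
\frac1{q_i}\le1+\kappa(1/p_*-1)+O(\epsilon_t).
\]
At an index attaining $\kappa$, this yields $\kappa=1+O(\epsilon_t)$. Thus $q_i\ge p_*-O(\epsilon_t)$ for all $i$.

Put $\nu=(t+p_*)/\sqrt t$, so that $\nu-\sqrt t=\nu/(\nu^2+\theta)$, and let
\[
\psi(t)=\log(\nu^2+\theta)-(\nu-\sqrt t)^2.
\]
The derivatives of $\psi(t)$ and of $n^{-1}\log E\det(t+BB^*)$ with respect to $\log t$ are $p_*$ and $n^{-1}\sum q_i$. Both functions equal $\log t+o(1)$ as $t\to\infty$. Integrating from $\delta$ to $\infty$ gives
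\[
n^{-1}\log E\det(\delta+BB^*)\le\psi(\delta)+O(\delta^{-2}/W).
\]
Finally $\nu^2+\theta=\nu/(\nu-\sqrt t)\ge1$, so $\nu\ge\sqrt{1-\theta}$. Hence $\nu^2+\theta\to1$ and $\psi(t)\to\theta-1$ as $t\to0$.
\end{proof}

\subsection{Lower tails}

If $H'$ is obtained from $H$ by deleting a row $y$, then
\begin{equation}\label{row}
\Delta(H)=\Delta(H')\big(1+y(I+H'^*H')^{-1}y^*\big).
\end{equation}
Averaging over some of the other rows leaves an expression $a(1+yAy^*)$, where $a>0$ and $0\le A\le I$ do not depend on $y$.

\begin{lemma}\label{bulk}
Let $H=H_0+(b_{ij}\xi_{ij})$ be a square matrix of order at most $n$, with $H_0$ deterministic and $0\le b_{ij}\le W^{-1/5}$. With probability at least $1-e^{-n/L}$,
\[
\log\Delta(H)\ge\log E\Delta(H)-o(n),
\]
where the error is uniform in $H_0$ and $(b_{ij})$.
\end{lemma}

\begin{proof}
Reveal the rows one at a time. By \eqref{row}, each row multiplies the conditional mean of $\Delta(H)$ by $G=(1+Q)/(1+\bar Q)$. Here $Q=(x+h)A(x+h)^*$, $x=(b_j\xi_j)$ is the random part of the row, and
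\[
\bar Q=EQ=hAh^*+v,\qquad v=\sum_jb_j^2A_{jj}\le n.
\]
Put $\tau=W^{-2/5}$. The part of $Q$ linear in $x$ and the off-diagonal quadratic part have variance $O(\tau\bar Q)$. Truncating $\xi$ at $\tau^{-1/4}$ shows that the diagonal part deviates from $v$ by at most $\tau^{1/4}\sqrt v+o(1)v$ in mean. Hence $E|G-1|=o(1)$.

Let $\mathcal E_1=\{G\le1/16\}$. If $1+v\le(1+\bar Q)/2$, this event forces $xAx^*\ge(1+\bar Q)/5$. So in all cases $P(\mathcal E_1)\le5(1+v)/(1+\bar Q)$. The event $\mathcal E_2=\{1+Q<c_0(1+v)/4\}$ is empty if $v\le1$. Otherwise Lemmas \ref{comp} and \ref{laplace} give $P(\mathcal E_2)\le e^{-c/\tau}\le1/n$. Therefore
\[
EG^{-1/2}\le4+CP(\mathcal E_1)\Big(\frac{1+\bar Q}{1+v}\Big)^{1/2}
+\big(P(\mathcal E_1)P(\mathcal E_2)(1+\bar Q)\big)^{1/2}\le C.
\]
Since $|1-G^{1/4}|^2\le|1-G|$, the Cauchy--Schwarz inequality gives $EG^{-1/4}\le1+o(1)$. Multiply these conditional bounds over the rows and apply Markov's inequality.
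\end{proof}

The next lemma is where the exponent $1/3$ arises. For disjoint index sets $\cR,\cC$, let $\cA$ be the set of remaining indices, and put
\[
\varphi=S(\cR,\cC),\qquad b=\varphi+|\cA|.
\]
Call the pair \emph{wide} if $b\ge W/L^2$, and \emph{good} if in addition $\varphi\ge b/L^2$.

\begin{lemma}\label{corner}
In cases {\rm(ii)} and {\rm(iii)} there is $C_0$ such that, with probability $1-O(n^{-2})$, for every good pair the submatrix of $X$ on $\cR\times\cC$ has at least $(1-\theta/2)\varphi$ singular values not less than $n^{-C_0}$.
\end{lemma}

\begin{proof}
With probability at least $1-n^{-2}$ we have $\max|\xi_{ij}|\le n^2$, and then $\|X\|\le n^3$. We first show that a fixed good pair fails on this event with probability at most $Ce^{-c\varphi W}$.

Let $r=\lceil(1-\theta/4)\varphi\rceil$, let $\Psi$ be the sum of the squared moduli of the minors of order $r$, and take $C_0=28/\theta$. Failure implies $\Psi\le n^{7r-C_0\theta\varphi/2}\le n^{-6r}$. Let $Y=(\sqrt{s_{ij}}\,\zeta_{ij})$ on $\cR\times\cC$. By Lemma \ref{comp} with $x=n^3$, it suffices to prove $P(s_r(Y)<1/n)\le e^{-c\varphi W}$, where $s_r$ is the $r$th largest singular value.

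Let $t_0$ be a small constant, $H=Y/\sqrt{t_0}$, and $N=\lfloor c_0t_0W\rfloor$. For a row $y$ of $H$ let $Q=yAy^*$ and $v$ be as in Lemma \ref{laplace}, with $\tau=1/(t_0W)$. If $E_1,\dots,E_N$ are independent standard exponential variables, that lemma gives
\[
E(1+Q)^{-N}=Ee^{-Q\sum E_l}\le Ee^{-c_0v\sum\min(E_l,1)}\le(1+c_0v/4)^{-N}.
\]
Start from a matrix with independent centered entries of variances $c_0s_{ij}/(4t_0)$, and replace its rows one at a time by those of $H$. By \eqref{row}, each replacement multiplies the mean of $\Delta$ over the unreplaced rows by $(1+Q)/(1+c_0v/4)$. Markov's inequality and \eqref{bethe} with $x_e=s_e$ show that, with probability at least $1-e^{-N\varphi}$,
\[
\log\Delta(H)\ge\varphi\log\frac{c_0}{4t_0}-2\varphi .
\]
On the other hand $\|Y\|_{\HS}^2\le4R_0^2\varphi$. If $s_r(Y)<1/n$, concavity of the logarithm gives $\log\Delta(H)\le(1-\theta/4)\varphi\log(C/t_0)+1$. The two bounds are incompatible for small $t_0$. This proves the estimate for one pair.

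It now suffices to show that, for $b_0\ge W/L^2$, the number of pairs with $b\le b_0$ is $\exp(o(b_0W/L^2))$. There are $e^{O(b_0L)}$ choices of $\cA$, and
\[
S(\cR^c,\cR)=S(\cR,\cR^c)\le b_0.
\]

In case (iii) we use the theorem of Karger and Stein \cite{KS}: for an integer $a$, a connected weighted graph on $n$ vertices has at most $n^{2a}$ cuts within a factor $a$ of the minimum. Applied to $S+S^T$, it leaves $\exp(O(b_0W/L^3))$ choices of $\cR$.

In case (ii), keep each element of $\cR$ independently with probability $p=CL/W$. By Bernstein's inequality, some outcome $\cR_1$ satisfies $|\cR_1|\le2pn$ and $|S(i,\cR_1)-pS(i,\cR)|\le p/6$ for all $i$. The set $\{i:S(i,\cR_1)\ge p/2\}$ differs from $\cR$ only at indices which send weight at least $1/3$ across the cut, so at no more than $6b_0$ indices. This leaves $\exp(O(nL^2/W+b_0L))$ choices of $\cR$. Finally $nL^2/W\le W^2/L^7\le b_0W/L^5$.
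\end{proof}

\subsection{Rescaled matrices}

From now on $t=\delta^4=W^{-1/10}$ and $\sigma=1-k/K$. For $u=(\alpha,\beta)\in\mathbb R^n\times\mathbb R^n$ define
\begin{gather*}
d_{ij}=\alpha_i-\beta_j,\qquad M(u)=(B_{ij}e^{d_{ij}}),\qquad\gamma(u)=\sum_i(\beta_i-\alpha_i),\\
F(u)=\log\det(t+M(u)M(u)^*)+2\sigma\gamma(u).
\end{gather*}
We call $u$ a \emph{scaling} if $\alpha\le\beta$ and both vectors are constant on each block. By \eqref{cb}, $F$ is convex, and its first term increases with $\alpha$ and decreases with $\beta$. Double stochasticity gives
\begin{equation}\label{ds}
\sum_es_ed_e=-\gamma(u).
\end{equation}

Given a scaling, a step $h>0$ and $a\in\mathbb Z$, consider the disjoint sets
\[
\cR_a=\{i:\alpha_i\ge(a+2)h\},\qquad\cC_a=\{j:\beta_j\le(a-1)h\}.
\]
Let $\cA_a$ and $\varphi_a$ be the associated quantities. Let $r_a$ be the number of singular values not less than $n^{-C_0}$ of the submatrix of $X$ on $\cR_a\times\cC_a$. The following lemma adds up the contributions of these submatrices to
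\[
g(u)=\log\Delta(M(u)/n^4).
\]

\begin{lemma}\label{levels}
If $\|B\|_{\HS}\le n^3$ and $h\ge(C_0+4)L$, then
\[
g(u)\ge2\big(h-(C_0+4)L\big)\sum_ar_a-1.
\]
\end{lemma}

\begin{proof}
Round $\alpha$ down and $\beta$ up to multiples of $h$. This does not increase $g$. Let $V$ be the $2n\times n$ matrix with $B/n^4$ on top of $I$, and regard $u$ as a diagonal matrix of order $2n$. Then $g(u)=\log\det(V^*e^{2u}V)-2\sum_j\beta_j$.

Suppose that a vector $u'$ attains its maximum $x$ on all of a set $T$ of coordinates. Let $V_T$ consist of the corresponding rows of $V$. Adding $H1_T$ to $u'$, with $H>0$, increases the log determinant by
\[
\log\det\big(I+(e^{2H}-1)V_T(V^*e^{2(u'-x)}V)^{-1}V_T^*\big).
\]
Since $V^*e^{2(u'-x)}V\le V^*V$, we get $g(u'+H1_T)-g(u')\ge g(H1_T)-g(0)$.

Build the rounded vector from a constant vector by raising its upper level sets in turn. This takes at most $2n$ steps, and $g(0)\le n^{-2}$. A step of height $H=jh$ covers $j$ intervals $[ah,(a+1)h]$. For each such $a$, the matrix $M(H1_T)$ contains $e^H$ times the submatrix of $X$ on $\cR_a\times\cC_a$. Thus $g(H1_T)\ge2(jh-(C_0+4)L)\max r_a$, the maximum being over these $j$ values of $a$. Summing over the steps proves the lemma.
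\end{proof}

\begin{proposition}\label{gauge}
For each $\varepsilon>0$, with probability $1-O(n^{-2})$, every scaling satisfies $F(u)\ge n(\theta-1-\varepsilon)$.
\end{proposition}

\begin{proof}
We work on the event that $\max|\xi_{ij}|\le n^2$, so that $\|B\|_{\HS}\le n^3$, and that the conclusion of Lemma \ref{upper} holds. In cases (ii) and (iii) we add the conclusion of Lemma \ref{corner}.

{\it Step 1: finitely many scalings suffice.} Suppose that the values of $u$ leave a gap of length $H>20L$, and shrink it to $20L$. Both before and after, deleting the entries with $\alpha_i$ below and $\beta_j$ above the gap changes $F$ by at most $n^{-10}$. Once they are deleted, every minor is a constant times $e^{jH}$ with $j\ge0$. Also $\gamma$ does not increase when the gap shrinks. So $F$ increases by at most $2n^{-10}$.

Shrink all gaps, translate, and round $\alpha$ down and $\beta$ up to multiples of $1/n$. At an additive cost of at most $5$, we reach the set $\cU$ of scalings with values in $n^{-1}\mathbb Z\cap[0,n]$. Since $|\cU|\le\exp(n/L^{18})$, we may fix $u\in\cU$ and discard a bounded number of events of probability at most $e^{-n/L^3}$.

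{\it Step 2: a second moment bound.} For any fixed scaling, call a position $e$ \emph{big} if $s_ee^{2d_e}>W^{-1/2}$. Let $\rho$ be the largest size of a matching of big positions. By K\H onig's theorem, $\rho$ rows and columns cover the big positions. So their total $S$-weight is at most $\rho$. Moreover, if $M^\circ$ is $M$ with the big entries replaced by zero, then $M-M^\circ$ has rank at most $\rho$.

Let $H$ be $M$ or $M^\circ$, and condition on the big entries. A big position has $\alpha_i>\beta_j\ge\alpha_j$. Hence the conditional mean $H_0$ of $H$ is triangular when the indices are ordered by $\alpha$, with diagonal entries $-ze^{d_{ii}}$. Expand each minor in \eqref{cb} into monomials in the remaining random entries. These monomials are orthogonal, and their coefficients are minors of $H_0$. Keep only the off-diagonal monomials whose coefficient is a principal minor. This shows that the conditional mean of $\det(t+HH^*)$ is at least $t^nZ(\omega)$, where
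\[
\omega_{ii}=\theta e^{2d_{ii}}/t,\qquad\omega_e=s_ee^{2d_e}1_{\{e\text{ not big}\}}/t\quad\text{off the diagonal}.
\]
Lemma \ref{bulk}, applied to $H/\sqrt t$, gives
\begin{equation}\label{sm}
\log\det(t+HH^*)\ge\log(t^nZ(\omega))-o(n).
\end{equation}
The same argument applies to a fixed principal submatrix.

Let $\cK$ be a set of off-diagonal positions that are not big, and let $S(\cK)$ be its weight. Use \eqref{bethe} with $x_{ii}=\sigma\theta$, with $x_e=\sigma(1-\theta)s_e$ on $\cK$, and with $x_e=0$ elsewhere. Off the diagonal use $(1-x)\log(1-x)\ge-x$. Since $(1-\sigma)w\to0$, we obtain
\begin{multline}\label{basic}
\log\det(t+HH^*)+2\sigma\gamma\ge n(\theta-1)+2\sigma(1-\theta)\Big(\gamma+\sum_{e\in\cK}s_ed_e\Big)\\
-C_1w\big(n-S(\cK)\big)-o(n).
\end{multline}

{\it Step 3: a multiple of $u$ has small $\rho$.} Suppose that $F(u)<n(\theta-1-\varepsilon)$. Since $F\ge n\log t+2\sigma\gamma$, we have $\gamma(u)\le nw$. Let $N$ be a large constant depending only on $\xi$, and let $\ell$ be a fixed integer. Write $\rho_l$ for the value of $\rho$ at the scaling $N^{-l}u$. We claim that
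\begin{equation}\label{crude}
F(u)\ge-Cn+cw\sum_{l=1}^\ell N^l\rho_l,
\end{equation}
with $C$ and $c$ independent of $\ell$.

The sets of big positions decrease with $l$. Take a maximal matching for $l=\ell$ and extend it to maximal matchings for $l=\ell-1,\dots,1$. The result $\mathcal M$ contains at least $\rho_l/2$ positions that are big for $N^{-l}u$. For $e\in\mathcal M$ let $l(e)\le\ell$ be the largest $l$ for which $e$ is big. Then
\[
\sum_{e\in\mathcal M}N^{l(e)}\ge\frac14\sum_{l=1}^\ell N^l\rho_l .
\]
Since $s_e\le1/W$, the variance $v_e=s_ee^{2d_e}$ of this entry of $M(u)$ satisfies $\log v_e\ge(N^{l(e)}-2)w/2$.

Start with the principal submatrix $H$ of $M(u)$ on the indices not occurring in $\mathcal M$. Keep only the diagonal matchings in \eqref{sm}, and use $t+x\ge t^{1-\sigma}x^\sigma$. This gives
\[
\log\det(t+HH^*)\ge n\log\theta-2\sigma\gamma(u)-o(n).
\]
Now adjoin the row and the column of each $e\in\mathcal M$ in turn. By \eqref{cb}, adjoining a row and a column always multiplies $\det(t+HH^*)$ by at least $t$. Given its other entries, the new determinant has the form $\|x+\sqrt{v_e}\,\xi_ey\|^2$, where $\|y\|^2$ is the old determinant. So, with conditional probability at least $c$, the factor is at least $cv_e\ge\exp(N^{l(e)}w/4)$. Finally adjoin the remaining rows and columns, at most $|\mathcal M|$ of each. By Hoeffding's inequality, outside an event of probability $e^{-n/L^3}$ the logarithm has grown by at least
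\[
\sum_{e\in\mathcal M}\big(cN^{l(e)}w/4-w/5\big)-n .
\]
For large $N$ this proves \eqref{crude}.

As $F(u)<0$, there is $l\le\ell$ such that $\lambda=N^{-l}$ satisfies $w\rho_l\le C\lambda n/\ell$. By convexity and Lemma \ref{upper},
\[
F(\lambda u)\le(1-\lambda)F(0)+\lambda F(u)\le n(\theta-1)-\lambda\varepsilon n+o(n).
\]
In Steps 4 and 5 we prove, with $C$ independent of $\ell$, that
\begin{equation}\label{goal}
F(\lambda u)\ge n(\theta-1)-Cw\rho_l-o(n).
\end{equation}
This is a contradiction if $\ell$ is large in terms of $\varepsilon$. In those steps all notation refers to the scaling $\lambda u$. In particular $\rho=\rho_l$ and $\gamma\le nw$.

{\it Step 4: case {\rm(i)}.} Let $\cK$ consist of the off-diagonal positions $(i,j)$ such that neither $(i,j)$ nor $(j,i)$ is big. Then $n-S(\cK)\le2\rho+n/W$. The omitted set is symmetric, and $d_{ij}+d_{ji}=d_{ii}+d_{jj}\le0$. So \eqref{ds} gives $\gamma+\sum_{\cK}s_ed_e\ge0$, and \eqref{basic} with $H=M$ proves \eqref{goal}.

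{\it Step 5: cases {\rm(ii)} and {\rm(iii)}.} Here $L\le Cw$. Put $h=C_2L$ with $C_2$ a large constant. Let $\chi(d)$ be the point of $[-h,h]$ nearest to $d$.

The function $s\mapsto\log(t+s^2)-\log(1+s^2/n^8)$ increases from $\log t$ to $8L$. Interlacing of singular values and $\|M^\circ\|_{\HS}\le n^3$ therefore give
\[
\log\det(t+MM^*)\ge\log\det(t+M^\circ M^{\circ*})+g-9L\rho-1.
\]
Apply \eqref{basic} to $M^\circ$, with $\cK$ the set of off-diagonal positions that are not big and have $d_e\ge-h$. We may assume $C_1w\le2\sigma(1-\theta)h$, which accounts for the positions with $d_e<-h$. Hence
\begin{equation}\label{five}
F\ge n(\theta-1)+g+2\sigma(1-\theta)\Big(\gamma+\sum_es_e\chi(d_e)\Big)-CL\rho-o(n).
\end{equation}

Call $a\in\mathbb Z$ wide or good if the pair $(\cR_a,\cC_a)$ is so, and \emph{narrow} if it is not wide. Let $U$ be the union of the $\cA_a$ over narrow $a$. We claim that $|U|\le20n/L^2$. Group the narrow $a$ according to $\lfloor4|\cC_a|/W\rfloor$. There are at most $5n/W$ groups. Let $a\le a'$ be in one group, and let $Y$ be the complement of $\cC_a\cup\cR_{a'}$. It contains $\cA_{a''}$ for all $a\le a''\le a'$, and
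\[
|Y|=|\cC_{a'}|-|\cC_a|+|\cA_{a'}|\le W/2.
\]
Consequently
\[
|Y|/2\le S(Y,Y^c)\le S(\cC_a^c,\cC_a)+S(\cR_{a'}^c,\cR_{a'})\le2W/L^2.
\]
Each group thus contributes at most $4W/L^2$ indices, which proves the claim.

Let $\pi:\mathbb R\to\mathbb R$ be continuous, with slope $0$ on $[ah,(a+1)h]$ for narrow $a$ and slope $1$ elsewhere. Put $\hat d_{ij}=\pi(\alpha_i)-\pi(\beta_j)$. As in \eqref{ds}, $\sum s_e\hat d_e\ge-\gamma$. If $i\notin U$, then $\pi$ has slope $1$ within distance $h$ of $\alpha_i$, so $\chi(d_{ij})=\chi(\hat d_{ij})$ for all $j$. Moreover,
\[
\hat d_{ij}-\chi(\hat d_{ij})\le h\,\#\{a\text{ wide}:i\in\cR_a,\ j\in\cC_a\}+4h1_{\{d_{ij}>h\}}.
\]
The positions with $d_e>h$ have weight at most $\rho+1$, because those that are not big have $s_e\le n^{-2}$. It follows that
\[
\gamma+\sum_es_e\chi(d_e)\ge-h\sum_{a\text{ wide}}\varphi_a-4h(\rho+1)-2h|U|.
\]
A wide $a$ that is not good has $\varphi_a\le2|\cA_a|/L^2$. Since $h\sum_a|\cA_a|\le\gamma+4nh=O(nL)$, these $a$ contribute $o(n)$, as does $h|U|$. So \eqref{five} becomes
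\[
F\ge n(\theta-1)+g-2(1-\theta)h\sum_{a\text{ good}}\varphi_a-CL\rho-o(n).
\]
Lemmas \ref{corner} and \ref{levels} give
\[
g\ge2(1-\theta/2)\big(h-(C_0+4)L\big)\sum_{a\text{ good}}\varphi_a-1.
\]
For large $C_2$ this compensates the negative sum, and \eqref{goal} follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use the following theorem of Gurvits \cite{Gu}. If $p$ is a homogeneous real stable polynomial with nonnegative coefficients, then its coefficient of $y^\kappa$ is at least
\[
\prod_i\frac{\kappa_i^{\kappa_i}e^{-\kappa_i}}{\kappa_i!}\ \inf_{y>0}\frac{p(y)}{y^\kappa}.
\]
Nonzero polynomials $\det(\sum y_iA_i)$ with positive semidefinite $A_i$ belong to this class.

Let $D_1$ and $D_2$ be the diagonal matrices equal to $x_c+y_c$ and $y_c$, respectively, on $V_c$. Put $p(x,y)=\det(tD_1+BD_2B^*)$. By the Cauchy--Binet formula, its coefficient of $\prod_cx_c^ky_c^{|V_c|-k}$ is
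\begin{equation}\label{coef}
\sum_{(I,J)\text{ balanced}}t^{|I|}|B(I,J)|^2\prod_c\binom{|I_c|}k .
\end{equation}
Given $x,y>0$, define a scaling $u$ by $D_1=e^{-2\alpha}$ and $D_2=e^{-2\beta}$. Since $x_c\le x_c+y_c$ and $|V_c|-k\ge\sigma|V_c|$, the ratio of $p(x,y)$ to this monomial is at least $e^{F(u)}$. The product of the $2m$ prefactors is at least $n^{-2m}=e^{-o(n)}$. By Proposition \ref{gauge}, \eqref{coef} is therefore at least $\exp(n(\theta-1-\varepsilon)-o(n))$.

The product of the binomial coefficients is at most $2^{|I|}$. Also $t=\delta^4$ and $\sum_{|I|=|J|}(2\delta^2)^{|I|}\le(1+\sqrt2\,\delta)^{2n}=e^{o(n)}$. Hence some balanced pair satisfies
\[
\delta^{2|I|}|B(I,J)|^2\ge\exp\big(n(\theta-1-\varepsilon)-o(n)\big).
\]
By \eqref{m1}, so does the pair of Theorem \ref{minor}. For that pair, \eqref{cb} and Lemma \ref{upper} give
\[
\delta^{|I|}|B(I,J)|^2\le\exp\big(n(\theta-1)+o(n)\big).
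\]
Comparing the two bounds, we find $w|I|\le40\varepsilon n+o(n)$. Now \eqref{m2} yields
\[
\log|\det B|^2\ge n(\theta-1)-C\varepsilon n-o(n)
\]
with probability $1-O(n^{-2})$. Lemma \ref{upper} gives the matching upper bound. By the Borel--Cantelli lemma, for each $z$ with $0<|z|<1$,
\[
U_n(z):=\frac1n\log|\det(X-zI)|\longrightarrow\frac{|z|^2-1}2\quad\text{almost surely.}
\]

By Fubini's theorem, almost surely this holds for almost every $z$ in the unit disk. There $E|\det(X-zI)|^2=\operatorname{per}(S+|z|^2I)\le2^n$. Integrate over the disk and use the Borel--Cantelli lemma and the submean inequality. This shows that, almost surely, the subharmonic functions $U_n$ are uniformly bounded above on compact subsets of the disk.

Every subsequence of such a sequence either tends to $-\infty$ locally uniformly or has a further subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. Hence $U_n\to(|z|^2-1)/2$ in $L^1_{\rm loc}$ of the disk. Taking Laplacians, we see that $\mu_n$ converges vaguely on the open disk to the measure with density $1/\pi$. That measure has mass one, so the convergence is weak on $\mathbb C$. \qed

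\subsection{Sharpness}\label{example}

We verify Remark \ref{sharp}. Chains of dense blocks joined by single edges were used for a matching problem in \cite{GKK}.

Let $p=P(\xi=0)>0$. Let $W\ge L^{400}$ be an integer dividing $n$, with $W^3L=o(n)$, and put $q=\lceil3L/p\rceil$. Split the indices into blocks of size $W$. Call $W^2q$ of them \emph{cells}, and arrange the others in a sequence of \emph{layers}. Define the nonzero variances as follows.
\begin{itemize}
\item Within a layer the variance is $1/(4W)$. From each layer to the next it is $3/(4W)$.
\item Within a cell the variance is $1/W$, except at the diagonal position of one marked index, where it is $1/(4W)$.
\item For each $i$ in the last layer and $j$ in the first, take $q$ unused cells, with marked indices $a_1,\dots,a_q$. Each step of the path $i\to a_1\to\dots\to a_q\to j$ has variance $3/(4W)$.
\end{itemize}
This profile is doubly stochastic, has largest entry $1/W$, and satisfies (H) with $D=2$.

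With probability at least $1-W^2(1-p)^q\ge1-1/n$, every one of the paths contains a zero entry. Then $X$ is block triangular, and its diagonal blocks are the layers and the cells. The cells contain $o(n)$ indices. By Schur's inequality and the law of large numbers, $\int|z|^2d\mu_n\le1/4+o(1)$ with probability tending to one. The uniform distribution on the disk has second moment $1/2$, so the circular law fails.

\end{document}
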